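\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\ls}{\lesssim}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\re}{Re}
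\DeclareMathOperator{\im}{Im}

\title{Asymptotic stability of self-similar capillary water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that self-similar recoil is an attractor for two-dimensional capillary water waves. Smooth data close to a rounded wedge of small slope generate a unique global smooth solution. Its rescaled profile converges, at rate $t^{-2/3+\delta}$, to a self-similar profile that depends only on the slope. As a consequence, self-similar corner formation and retraction is a limit of globally smooth flows, and the limit does not depend on how the corner is rounded. The proof combines energy estimates without any scaling loss with an exact momentum balance along rays.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The equations}
An ideal irrotational fluid occupies $\Omega(t)=\{y<\eta(x,t)\}$ and moves under surface tension alone. Let $\Phi$ be its potential, $\psi$ the trace of $\Phi$, and $G(\eta)$ the Dirichlet-to-Neumann operator. Then
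\begin{equation}\label{ww}
\eta_t=G(\eta)\psi,\qquad
\psi_t=\kappa-\frac12\psi_x^2+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)},\qquad
\kappa=\frac{\eta_{xx}}{(1+\eta_x^2)^{3/2}}.
\end{equation}
The system is invariant under the scaling
\begin{equation}\label{scal}
\eta^{[t_0]}(x,t)=t_0^{-2/3}\eta(t_0^{2/3}x,t_0t),\qquad
\psi^{[t_0]}(x,t)=t_0^{-1/3}\psi(t_0^{2/3}x,t_0t).
\end{equation}
We call $(\eta^{[t_0]},\psi^{[t_0]})|_{t=1}$ the \emph{profile at time $t_0$}. A solution is self-similar if its profile is constant:
\begin{equation}\label{ss}
\eta_s(x,t)=t^{2/3}f_s(x/t^{2/3}),\qquad \psi_s(x,t)=t^{1/3}\varphi_s(x/t^{2/3}).
\end{equation}
Here $s$ is the slope of the wedge $y=s|x|$ from which the solution starts at rest. We study whether flows that are not self-similar approach \eqref{ss}.

\subsection{Historical background}

\subsubsection*{Self-similar recoil}
Keller--Miksis \cite{KM} proposed \eqref{ss} as the description of the recoil of a fluid wedge. It has since been studied numerically and by formal asymptotics, see for instance \cite{Bil,SL}. Carballeira, Castro-L\'opez, Garc\'ia-Ju\'arez, G\'omez-Serrano and Pasquariello \cite{CCGGP} recently proved that profiles exist for small $s$, using a regularization of the Hamiltonian and degree theory. Their argument concerns the stationary profile equations and gives no information on nearby flows. They also point out that a corner lies outside the known Cauchy theory. A real tip is always rounded at some scale, so it remained to be shown that classical solutions follow \eqref{ss}.

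\subsubsection*{The Cauchy problem}
For decaying data, \eqref{ww} is locally well-posed; see Alazard--Burq--Zuily \cite{ABZ} and, at lower regularity, Wan \cite{Wan}. Small localized data give global solutions. This was proved by Germain--Masmoudi--Shatah \cite{GMS} in three dimensions, and by Ifrim--Tataru \cite{IT} and Ionescu--Pusateri \cite{IP} in two. The main difficulty in two dimensions is a strong quadratic resonance at frequency zero, and both results assume decay at low frequencies. The weaker assumption, that of \cite{IP}, is that $\eta$ vanishes at infinity and lies in $\dot H^{1/2+p}$ for a very small $p>0$. A rounded wedge lies in $\dot H^\gamma$ only for $\gamma>3/2$. It misses that assumption by a full derivative and sits exactly at the scaling threshold.

\subsubsection*{Self-similar dynamics for dispersive equations}
Small solutions of the modified KdV equation approach a self-similar solution; see Harrop-Griffiths \cite{HG}, Germain--Pusateri--Rousset \cite{GPR} and Correia--C\^ote--Vega \cite{CCV}. For corners of the binormal flow see Banica--Vega \cite{BV}. These problems are semilinear, or reduce to semilinear ones. We know of no earlier result of this type for water waves.

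\subsection{Main results}
By a \emph{smooth solution} of slope $s$ we mean a solution of \eqref{ww} such that $\eta-s\ang x$ and $\psi$ are continuous in time with values in $H^\infty=\bigcap_mH^m(\R)$. It is convenient to prescribe the data at $t=1$.

\begin{thm}\label{main}
For every $\delta>0$ there are an integer $m$ and constants $\bar\e,C>0$ with the following property. Let $\eta_0=s\ang x+h_0$, where $h_0,\psi_0\in H^\infty$ and
\[
\e_0:=|s|+\|(h_0,\psi_0)\|_{H^{m+2}}+\|xh_0'\|_{H^{1/2}}+\|x\psi_0'\|_{L^2}\le\bar\e .
\]
\begin{enumerate}
\item[(i)] There is a unique smooth solution on $[1,\infty)$ with data $(\eta_0,\psi_0)$. On its surface,
\[
|\eta_x|\le C\e_0,\qquad
|\nabla\Phi|\le \frac{C\e_0}{(|x|+t^{2/3})^{1/2}},\qquad
|\kappa|\le C\e_0\frac{(|x|+t^{2/3})^{1/2}}{t}.
\]
\item[(ii)] There is a self-similar solution \eqref{ss}, with a smooth even profile that depends only on $s$, such that for $t\ge1$
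\[
\|\eta-\eta_s\|_{L^\infty\cap\dot H^{1/2}}+\|\psi-\psi_s\|_{L^2}\le C\e_0t^{\delta},\qquad
\|\p_x(\eta-\eta_s)\|_{L^\infty}\le C\e_0t^{-2/7+\delta}.
\]
\item[(iii)] The profile satisfies
\[
\ang x^{2/3}\big|f_s-s|x|\big|+\ang x^{3/2}|f_s'-s\sgn x|+\ang x^{-1/2}|f_s''|
+\ang x|\varphi_s|+\ang x^{1/2}|\varphi_s'|\le C|s|.
\]
\end{enumerate}
\end{thm}

The error $t^\delta$ in (ii) should be compared with the length scale $t^{2/3}$ of the recoil. The rates for $f_s'$, $f_s''$ and $\varphi_s'$ in (iii) are those of the linear asymptotics in \cite[Section 1.4]{CCGGP}.

\begin{cor}[Selection by smoothing]\label{select}
Let $(\eta_0,\psi_0)$ be as in Theorem \ref{main} with $\delta=1/2$, and let $\ell>0$. The solution $(\eta^\ell,\psi^\ell)$ with data $(\ell\eta_0(x/\ell),\ell^{1/2}\psi_0(x/\ell))$ at $t=0$ is smooth for all $t\in\R$. As $\ell\to0$,
\[
\|\eta^\ell(\cdot,t)-\eta_s(\cdot,|t|)\|_{L^\infty}+\|\psi^\ell(\cdot,t)-\sgn(t)\psi_s(\cdot,|t|)\|_{L^2}\to0
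\]
locally uniformly in $t$. For $t\ne0$ the slopes converge uniformly.
\end{cor}

The limit forms the corner $s|x|$ at $t=0$ and then retracts by time reversal. This is the scenario of \cite[Corollaries 1.2 and 1.4]{CCGGP}, and the corollary shows that smooth flows select this continuation through the singularity.

\begin{rem}
The proof does not use the existence theorem of \cite{CCGGP}, and so gives a second construction of self-similar profiles. We do not prove uniqueness for the profile equations, and we do not claim that every profile obtained in \cite{CCGGP} equals ours up to time reversal. Large slopes, and general data with an exact corner, are not treated.
\end{rem}

\subsection{Discussion of the proof}
The tip emits waves. At position $x$ they have wave number $k\approx x^2/t^2$ and slope $\e(tk^{3/2})^{-1/2}$. Cubic interactions therefore act at the rate $\e^2/t$ at every frequency between $t^{-2/3}$ and $1$, and even a logarithmic loss in the sum over frequencies would destroy the argument.

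\textbf{\emph{Energy estimates.}} Different frequencies occupy different regions, so the product of velocity and curvature is $O(\e^2/t)$ at each point. We encode this in a pointwise condition \eqref{H}. Under this condition we bound the linearized flow in $H^{1/2}\times L^2$, and all high Sobolev norms, on a unit time interval. Iterating with \eqref{scal} costs a factor $t^\delta$. We use the arclength variables of \cite{HLS,AM}, Alinhac's good unknown as in \cite{ABZ}, and a normal form \cite{Sh}. The estimates are in the spirit of the balanced cubic estimates of Ai--Ifrim--Tataru \cite{AIT}; see also \cite{Wan}. The additional device here is to displace each frequency of the perturbation along the normal averaged at that frequency.

\textbf{\emph{Stress balance along rays.}} The scaling derivative of the solution solves the linearized equation, so the profile solves the self-similar equations with a small error. As in \cite{HG,GPR}, this is what gives convergence. It also recovers \eqref{H} away from the local wave number. At that wave number we need a bound with no loss. We obtain it from the stress introduced in \cite[Section 3]{CCGGP}, which is the flux of the momentum along the wedge (compare \cite{AlIT}). This avoids computing any cubic term.

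\subsection{Outline}
Section \ref{s2} contains the formulation and the control condition. Section \ref{s3} proves the energy estimates and the local theory. Section \ref{s4} improves the control condition, and Section \ref{s5} concludes. The estimates for the Cauchy integral are in Appendix \ref{app}.

\subsection{Notation}
We identify $\R^2$ with $\mathbb C$ and write $a\cdot b=\re(\bar ab)$, $\ang x=(1+x^2)^{1/2}$, $\|\cdot\|_p=\|\cdot\|_{L^p}$ and $\X=H^{1/2}\times L^2$. The Hilbert transform is $H$, so that $|D|=H\p$. We write $[b]_\alpha$ for the H\"older seminorm and $\osc_\mu b$ for the oscillation on intervals of length $1/\mu$. The multiplier $\Lambda$ has a smooth positive even symbol equal to $|\xi|$ for $|\xi|\ge1$.

Frequencies $\la,\mu,\mu'\ge1$ are dyadic, and $b_\la=P_\la b$ with $P_1=P_{\le1}$. When $\mu$ is fixed we put
\[
b_<=P_<b=P_{\le\max(1,\mu/32)}b,\qquad b_>=b-b_<.
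\]
The paraproduct is $T_bg=\sum_\mu b_<g_\mu$. A multiplier is \emph{adapted to $\la$} if its symbol is supported in $|\xi|\approx\la$ and its $j$th derivative is $O(\la^{-j})$ for every $j$.

\section{Formulation and preliminaries}\label{s2}

\subsection{Arclength variables}
Let $z(\sigma,t)$ parametrize the surface by arclength, with $\sigma=0$ at $x=0$. Put $\tau=z_\sigma=e^{i\theta}$ and $\nu=i\tau$, so that $\kappa=\theta_\sigma$. Let $\phi$ be the trace of $\Phi$ and $\N$ the normal derivative of the harmonic extension. The velocity on the surface is
\[
v=(u+in)\tau,\qquad u=\phi_\sigma,\qquad n=\N\phi.
\]
We have $z_t=(\beta+in)\tau$, and $|z_\sigma|=1$ forces $\beta_\sigma=n\kappa$. The derivative $\D=\p_t-\beta\p_\sigma$ follows the normal motion. Bernoulli's law $\Phi_t=\kappa-\frac12|v|^2$ gives $\D\phi=\kappa+\frac12(n^2-u^2)$. Using also $\D v=\nabla\Phi_t+n\p_\nu v$, we find
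\begin{equation}\label{arc}
\D\theta=n_\sigma,\quad
\D u=\kappa_\sigma+nn_\sigma-uu_\sigma+n\kappa u,\quad
\D n=\N(\kappa-\tfrac12|v|^2)-(un)_\sigma+n^2\kappa .
\end{equation}
We write $\p=\p_\sigma$, and for $m\ge3$ we set $E_m=\|\kappa\|_{H^{m-1/2}}+\|(u,n)\|_{H^m}$.

\subsection{The control condition}
\begin{dfn}
Let $k(\sigma)$ be either $1$ or $\ang\sigma^2$, and put $e_\la=\min(\la/k,k/\la)^{1/3}$. The control condition with constant $\e$ is
\begin{equation}\label{H}\tag{H}
\|\theta\|_\infty\le\e,\qquad
\la^{-1/4}|\kappa_\la|+\la^{1/4}(|u_\la|+|n_\la|)\le\e\,e_\la\quad\text{for all }\la\text{ and }\sigma .
\end{equation}
\end{dfn}

In Sections \ref{s2} and \ref{s3} we assume \eqref{H} with $\e\le\e_*$, a small absolute constant. Implicit constants are absolute, or depend only on $m$.

\subsubsection*{Freezing the weight}
For each $j\in\mathbb Z$, \eqref{H} holds with the constant $k(j)$ in place of $k$, up to a factor $C\ang{\sigma-j}$. Multipliers with smooth symbols have kernels that decay rapidly beyond unit distance, so they tolerate polynomial weights. Suppose an estimate is proved for constant $k$, using only products and such multipliers. It then holds near $j$ with $k=k(j)$, the $L^2$ norms on its right-hand side being weighted by $\ang{\sigma-j}^{-2}$. Summing squares over $j$ gives the global estimate. \emph{In all such estimates we therefore treat $k\ge1$ as a constant.} The nonlocal operators are handled separately in Lemma \ref{dn}.

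Put $r=\mu/k$ and
\[
\tilde e_\mu=\min(r^{1/3},r^{-1/4}),\quad \hat e_\mu=\min(r^{1/4},r^{-1/3}),\quad
d_\mu=\min(r,r^{-1})^{1/12}+\mu^{-1/12}.
\]
Then
\begin{equation}\label{sum}
\sum_\mu d_\mu\ls1,\qquad r^{\pm1/4}e_\mu+r^{-1/4}\tilde e_\mu+r^{1/4}\hat e_\mu\ls d_\mu,\qquad r^{1/4}\tilde e_\mu\le1 .
\end{equation}
For $\vartheta\in\{\theta,\tau,\nu\}$ and $b\in\{u,n,v,n\tau\}$ we have
\begin{equation}\label{el}
\begin{gathered}
|b|\ls\e k^{-1/4},\qquad |\vartheta_\sigma|+[b]_{1/2}\ls\e k^{1/4},\qquad [b]_{7/12}\ls\e k^{1/3},\\
\mu^{3/4}|\vartheta_>|+\mu^{1/4}|b_\mu|+\mu^{-3/4}|\p b_<|\ls\e e_\mu,\\
\mu^{3/4}\osc_\mu\vartheta+\mu^{-1/4}|\p\vartheta_<|\ls\e\tilde e_\mu,\qquad
\mu^{1/4}(\osc_\mu b+|b_>|)\ls\e\hat e_\mu .
\end{gathered}
\end{equation}
For $\theta,u,n$ these follow by summing \eqref{H}. The condition on $\theta$ bounds its seminorms of order $5/12$ and $13/12$, at distances at most one, by $C\e k^{-1/3}$ and $C\e k^{1/3}$. These bounds pass to $e^{i\theta}$, and the paraproduct decomposition then gives the bounds for $v$ and $n\tau$. The weight disappears from the following consequences, in which $b'$ is a second function from the same list:
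\begin{equation}\label{gl}
[\theta]_{3/4}+\|v\|_{C^{1/4}}\ls\e,\qquad \|\beta_\sigma\|_\infty+\|bb'\|_{C^{1/2}}\ls\e^2 .
\end{equation}
If $M$ is adapted to $\la$ or equals $P_{\le\la}$, an integration by parts shows that
\begin{equation}\label{com}
[\D,M]\text{ annihilates constants and has kernel }O\big(\e^2\la\ang{\la(\sigma-\sigma')}^{-\infty}\big).
\end{equation}
By the Coifman--Meyer commutator estimate \cite{CM}, $[\D,\Lambda^{1/2}]$ maps $H^{1/2}$ to $L^2$ with norm $O(\|\beta_\sigma\|_\infty)$.

\subsection{The Dirichlet-to-Neumann operator}
Let $\av$ denote the average between $\sigma$ and $\sigma'$, and define
\[
\K g(\sigma)=-\frac1\pi\int\frac{\Gamma(\sigma,\sigma')}{(\sigma-\sigma')^2}g(\sigma')\,d\sigma',\qquad
\Gamma=\frac{\tau(\sigma)\tau(\sigma')}{(\av\tau)^2}-1 .
\]
Differentiating Cauchy's formula shows that the trace $F$ of a holomorphic function in the Hardy space of $\Omega$ satisfies
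\begin{equation}\label{cauchy}
(1+iH)F_\sigma=-i\K F .
\end{equation}
This applies to $F=\bar v$. Write $\Gamma=i\Gamma_1+\Gamma_2$, where $\Gamma_1=\theta(\sigma)+\theta(\sigma')-2\av\theta$, and correspondingly $\K=i\K_1+\K_2$. With $\Theta_\sigma=\theta$,
\begin{equation}\label{K1}
\K_1g=\p[\Theta,H]g_\sigma .
\end{equation}
Let $\xi$ and $\xi'$ be the input and output frequencies. The symbol of this bilinear operator in $(\theta,g)$ has size $\min(|\xi|,|\xi'|)$. It vanishes unless $\xi\xi'<0$, in which case $\theta$ has frequency $|\xi|+|\xi'|$. Set
\[
\N_1=\sum_{\la,\mu\ge2}P_\la\K_1HP_\mu,\qquad \N_0=\Lambda+\N_1 .
\]

\begin{lem}\label{dn}
Under \eqref{H} the following hold.
\begin{enumerate}
\item[(a)] On $L^p$, $1\le p\le\infty$,
\[
\|P_\la\K_1P_\mu\|\ls\e(\la\wedge\mu)(\la\vee\mu)^{-3/4},\qquad
\|P_\la\K_2P_\mu\|\ls\e^2(\la\wedge\mu)^{1/4}(\la\vee\mu)^{-3/4}.
\]
\item[(b)] $\|(\N-\N_0)q\|_{H^{1/2}}\ls\|q\|_2$ and $\|(\N-\N_0)v\|_{C^{2/3}}\ls1$.
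\item[(c)] $|P_\la\K\bar v|\ls\e^2d_\la$. If $\la\ge2$ and $M$ is adapted to $\la$, then
\[
|[M,\tau]\bar v|+|n_\la-Hu_\la|\ls\e^2\la^{-1}d_\la.
\]
\item[(d)] $\|P_\la(\D n-|D|\kappa)\|_\infty\ls\la^{1/2}$.
\item[(e)] $\|\K_2\bar v\|_{H^{m+1/2}}\ls E_m$.
\end{enumerate}
\end{lem}
The proof is in Appendix \ref{app}.

\subsubsection*{Barriers}
Let $z_0\in\p\Omega$, $d\ge0$ and $|\gamma|\le1-\delta$, with $d>0$ if $\gamma<0$. If $\|\theta\|_\infty\ll\delta$, the harmonic function $\re(d+i(z-z_0))^\gamma$ is comparable to $(d+|z-z_0|)^\gamma$ in $\Omega$. For bounded harmonic functions, a bound by such a weight therefore passes from the boundary to the interior.

\section{A priori energy estimates}\label{s3}
In Sections \ref{nfs}--\ref{highs} we fix a smooth solution that satisfies \eqref{H} on an interval $I=[t_1,t_2]$ of length at most one.

\subsection{A normal form}\label{nfs}
Let $Z=\theta+i\Lambda^{-1/2}u$. For $\la\ge2$,
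\begin{equation}\label{Z}
|Z_\la|\ls\la^{-3/4}e_\la,\qquad |P_\la(\D+i\Lambda^{3/2})Z|\ls d_\la .
\end{equation}
The second bound follows from \eqref{arc}, \eqref{com} and Lemma \ref{dn}(c), because $|n\kappa u|\ls1$ and $|P_\la(n^2-u^2)|\ls k^{-1/4}\la^{-1/4}\hat e_\la$.

Write $U^+=U$ and $U^-=\bar U$. We call $Q(Z,U)$ \emph{admissible} if it is a finite sum of bilinear multipliers
\[
\sum_{\la,\mu,\mu'\ge2}P_{\mu'}Q_{\la\mu\mu'}(Z^\pm_\la,U_\mu^\pm)
\quad\text{with symbols of size}\quad(\la\wedge\mu\wedge\mu')(\la\wedge\mu')^{1/2}.
\]
Each symbol is regarded as a function of the smallest frequency and one of the other two, and the bound includes all scale-invariant derivatives. In the applications, the same formulas also produce blocks with $\la\wedge\mu\wedge\mu'=1$. These have size $O(\la^{1/2})$, so they are bounded on $L^2$ and are counted as errors.

\begin{lem}\label{nf}
Let $U=\Lambda^{1/2}a+ip$, where $a,p\in C^1(I;H^\infty)$ are real and solve
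\begin{equation}\label{red}
\D a+T_ua_\sigma-\Lambda p=Q_1+F_1,\qquad \D p+T_up_\sigma-a_{\sigma\sigma}=Q_2+F_2 .
\end{equation}
If $\Lambda^{1/2}Q_1+iQ_2$ is admissible, then $\|U(t)\|_2\ls\|U(t_1)\|_2+\int_{t_1}^t\|(F_1,F_2)\|_\X$.
\end{lem}

\begin{proof}
Let $\T$ be the skew-adjoint part of $T_u\p$. Both $T_u\p$ and $\Lambda^{1/2}T_u\p\Lambda^{-1/2}$ differ from $\T$ by admissible terms. Hence
\[
(\D+i\Lambda^{3/2}+\T)U=Q(Z,U)+F,\qquad \|F\|_2\ls\|U\|_2+\|(F_1,F_2)\|_\X,
\]
with $Q$ admissible. Summing over blocks gives
\begin{equation}\label{Qb}
\|P_\mu Q(Z,U)\|_2\ls\mu^{3/4}e_\mu\|U\|_2 .
\end{equation}

If $\xi_1+\xi_2+\xi_3=0$, every phase $\pm|\xi_1|^{3/2}\pm|\xi_2|^{3/2}\pm|\xi_3|^{3/2}$ has modulus at least $c\min|\xi_j|\max|\xi_j|^{1/2}$, and it controls its own scale-invariant derivatives. Dividing by the phases, we obtain $\B(Z,U)$ whose derivative along the free flow cancels $Q$. Its symbols have size
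\[
\big((\la\wedge\mu')/(\la\vee\mu\vee\mu')\big)^{1/2}.
\]
By Fourier series, each block is a rapidly convergent sum of terms $M_{\mu'}(M_\la Z^\pm\,M_\mu U^\pm)$ with adapted multipliers.

The sizes of the blocks, multiplied by $\la^{-3/4}$, are absolutely summable. By \eqref{com}, the commutators of $\D$ with the three multipliers therefore contribute $O(\|U\|_2)$ in $L^2$. After moving finitely many blocks of $Q$ into $F$, we also have $\|\B(Z,U)\|_2\le\frac12\|U\|_2$. Thus $\hat U=U+\B(Z,U)$ has norm comparable to that of $U$. Up to $O(\|U\|_2+\|F\|_2)$, it solves
\begin{equation}\label{hatU}
(\D+i\Lambda^{3/2}+\T)\hat U=\B((\D+i\Lambda^{3/2})Z,U)+\B(Z,Q(Z,U))+[\T,\B(Z,\cdot)]U .
\end{equation}

For each fixed $\la$ we have $\|\B(b_\la,U)\|_2\ls\|b_\la\|_\infty\|U\|_2$. For $\mu\gtrsim\la$ this follows by orthogonality. For $\mu\ll\la$, expand only in the frequency of $b$; this leaves a bounded multiplier acting on $U$. By \eqref{Z} and \eqref{sum}, the first term in \eqref{hatU} is $O(\|U\|_2)$.

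Split $\B=\B'+\B''$, where $\B'$ contains the blocks with $\la\ll\mu$. Then
\begin{gather*}
\|\B'(Z,U_\mu)\|_2\ls\mu^{-3/4}r^{1/4}\|U_\mu\|_2,\\
\|\B''(Z,U_\mu)\|_2+\|P_\mu\B''(Z,U)\|_2\ls\mu^{-3/4}e_\mu\|U\|_2 .
\end{gather*}
With \eqref{Qb}, the second term in \eqref{hatU} is bounded by $\sum_\mu(r^{1/4}+e_\mu)e_\mu\|U\|_2\ls\|U\|_2$.

At frequency $\mu$ the operator $\T$ has norm $O(\mu^{3/4}r^{1/4})$. So $\T\B''$ and $\B''\T$ are each bounded by $\sum r^{1/4}e_\mu$. Finally, at frequency $\mu$ both $\mu^{-1}\T$ and $\mu^{1/2}\B'$ are sums of operators $bM_\mu$, possibly composed with conjugation, where $|b|\ls k^{-1/4}$ and $|b_\sigma|\ls\mu^{3/4}e_\mu$. Hence $[\T,\B']$ has norm
\[
O(\mu^{1/2}\cdot\mu^{-1}\cdot k^{-1/4}\mu^{3/4}e_\mu)=O(r^{1/4}e_\mu)
\]
at that frequency, which is summable.

The right-hand side of \eqref{hatU} is thus $O(\|U\|_2)$. Since $i\Lambda^{3/2}+\T$ is skew-adjoint and $\beta_\sigma$ is bounded, Gronwall's inequality concludes the proof.
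\end{proof}

\subsection{The linearized equation}
\begin{prop}\label{lin}
There is an absolute constant $C_0$ with the following property. If $(\dot\eta,\dot\psi)\in C^1(I;H^\infty)$ solves the linearization of \eqref{ww} with a source $F$, then
\[
\|(\dot\eta,\dot\psi)(t)\|_\X\le C_0\Big(\|(\dot\eta,\dot\psi)(t_1)\|_\X+\int_{t_1}^t\|F\|_\X\Big).
\]
\end{prop}

\begin{proof}
\textit{Step 1: Choice of unknowns.}
In any parametrization the equations read $(z_t-v)\cdot\nu=0$ and $\phi_t-v\cdot z_t+\frac12|v|^2=\kappa$. We linearize at the Lagrangian parametrization. Let $\zeta,\dot\phi$ be the variations of $z,\phi$, and let $D_t=\D+u\p$. The variation of $\Phi$ has trace $q=\dot\phi-v\cdot\zeta$. Up to the source,
\begin{align}
D_t\zeta\cdot\nu&=\N q+\zeta\cdot\N v,\label{L1}\\
D_t\dot\phi-v\cdot D_t\zeta&=\zeta_{\sigma\sigma}\cdot\nu-2\kappa\,\zeta_\sigma\cdot\tau .\label{L2}
\end{align}
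By invariance under reparametrization, these equations depend only on
\begin{equation}\label{wq}
w=\zeta\cdot\nu=\dot\eta\cos\theta,\qquad q=\dot\psi-\Phi_y\dot\eta .
\end{equation}
By \eqref{gl}, the passage from $(\dot\eta,\dot\psi)$ to $(w,q)$ is an isomorphism of $\X$, and the source is transformed in the same way. The tangential part of $\zeta$ is free. We choose it by setting
\[
\zeta=T_\nu a,\qquad \dot\phi=p+T_na .
\]
We check below that this determines $(a,p)$.

Define $|b|_\mu=\|b\|_\infty+\mu^{-7/12}[b]_{7/12}$. Since $0<1/2<7/12$, Schur's test gives
\begin{equation}\label{prod}
\Big\|\sum_\mu b^{(\mu)}g^{(\mu)}\Big\|_{H^{1/2}}^2\ls\sum_\mu\mu\,|b^{(\mu)}|_\mu^2\|g^{(\mu)}\|_2^2
\end{equation}
whenever $g^{(\mu)}$ has frequencies $\ls\mu$. We say that $b$ is
\begin{align*}
&\text{of the \emph{first kind} if }\ \|b\|_\infty\ls\tilde e_\mu\ \text{ and }\ |b|_\mu\ls\min(1,r^{-1/4}),\\
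&\text{of the \emph{second kind} if }\ \|b\|_\infty\ls r^{1/4}\ \text{ and }\ |b|_\mu\ls r^{1/4}+r^{-1/3}.
\end{align*}
By \eqref{el}, the functions $\mu^{3/4}\nu_>$, $\mu^{-1/4}\p\nu_<$ and $\mu^{-3/4}\p(n\tau)_<$ are of the first kind. The functions $\mu^{1/4}u$, $\mu^{1/4}v$ and $\mu^{1/4}Hv_{\gg\mu}$ are of the second kind. The product of a function of the first kind with one of either kind has $|\cdot|_\mu\ls1$.

Since $\nu(\sigma')\cdot\nu(\sigma)-1$ is quadratic in $\theta(\sigma')-\theta(\sigma)$,
\begin{equation}\label{nn}
|\p^j\nu_<\cdot\nu-\delta_{j0}|\ls\e^2\mu^{j-3/2}\tilde e_\mu^2,\qquad j=0,1,2.
\end{equation}
Also $2(\nu_<\cdot\nu-1)=(|\nu_<|^2-1)-|\nu_>|^2$, so $\e^{-2}\mu^{3/2}(\nu_<\cdot\nu-1)$ is of the first kind. Hence $a\mapsto w=\nu\cdot T_\nu a$ differs from the identity by a smoothing operator that is small on $H^{1/2}$. Moreover $p=q+\sum_\mu(n_>-v\cdot\nu_>)a_\mu$. So $(a,p)$ is well defined and smooth, and $\|(a,p)\|_\X\approx\|(w,q)\|_\X$.

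Below, $\simeq$ denotes equality up to $O(\|(a,p)\|_\X+\|F\|_\X)$. The error is measured in $H^{1/2}$ in Step 2 and in $L^2$ in Step 3.

\textit{Step 2: The kinematic equation.}
The left-hand side of \eqref{L1} is
\[
\sum_\mu(\nu_<\cdot\nu)D_ta_\mu+(D_t\nu_<\cdot\nu)a_\mu .
\]
From $\D\nu=-n_\sigma\tau$ we get
\begin{equation}\label{Dnu}
D_t\nu_<=-\p(n\tau)_<+(n\kappa\nu)_<+[\D,P_<]\nu+u\,\p\nu_< .
\end{equation}
The last three terms have $|\cdot|_\mu\ls1$. For the first, $|\tau(\sigma')\cdot\nu(\sigma)|\le|\theta(\sigma')-\theta(\sigma)|$ gives $|\p(n\tau)_<\cdot\nu|\ls r^{1/4}\tilde e_\mu\le1$. Splitting $\nu=\nu_<+\nu_>$ upgrades this to a bound in $|\cdot|_\mu$. By \eqref{prod} and \eqref{com}, the left-hand side of \eqref{L1} is therefore $\simeq D_ta$, up to a further error $O(\e^2\|\D a\|_{H^{-1}})$.

On the right-hand side, Lemma \ref{dn}(b) lets us replace $\N$ by $\N_0$. Splitting $v=v_<+v_>$, we obtain
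\[
\N_0p+\sum_\mu\Big(\N_0\big((n_<-\nu_<\cdot v_<)a_\mu\big)+a_\mu\nu_<\cdot\N_0v_<-[\N_0,a_\mu\nu_<]\cdot v_>\Big).
\]
We treat the three terms of the sum in turn.

By \eqref{el},
\begin{equation}\label{fr}
|n_<-\nu_<\cdot v_<|+|u_<-\tau_<\cdot v_<|\ls\mu^{-3/4}\tilde e_\mu k^{-1/4}\le\mu^{-1}.
\end{equation}
Since $\N_0$ maps $H^{3/2}$ to $H^{1/2}$, the first term is $\simeq0$.

For the second, the symbol of \eqref{K1} gives $|P_\la\N_1v_<|\ls\min(d_\la,(\mu/\la)^{3/4})$, so $|\N_1v_<|_\mu\ls1$. By \eqref{cauchy} and Lemma \ref{dn}(c), $|\Lambda v_<+i\p v_<|_\mu\ls1$. By \eqref{fr}, $\nu_<\cdot(-i\p v_<)=-\tau_<\cdot\p v_<$ differs from $-\p u_<$ by a bounded function of frequency $\ls\mu$. So the second term contributes $-\sum a_\mu\p u_<$.

For the third, the symbol of $[\N_1,a_\mu\nu_<]$ has size $O(\mu)$. Indeed, if the input and output frequencies are both $\gg\mu$, this is the mean value theorem. Otherwise it holds for each half of the commutator separately. Hence, for $\la\gtrsim\mu$,
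\[
\|P_{\mu'}[\N_1,a_\mu\nu_<]v_\la\|_2\ls\mu(\mu\vee\mu')^{-3/4}\la^{-1/4}\|a_\mu\|_2,
\]
and these terms sum to $\simeq0$. Next,
\[
[\Lambda,a_\mu\nu_<]\cdot v_>=a_\mu[\Lambda,\nu_<]\cdot v_>+[\Lambda,a_\mu](\nu_<\cdot v_>).
\]
We use the identity
\begin{equation}\label{id}
[\Lambda,g]b=g_\sigma Hb\quad\text{if $b$ has much higher frequency than $g$.}
\end{equation}
It gives $|[\Lambda,\nu_<]v_{\gg\mu}|_\mu\ls1$. The frequencies of $v$ comparable to $\mu$ obey the same bound by \eqref{gl}. The identity also shows that $\sum_\mu[\Lambda,a_\mu]b^{(\mu)}\simeq0$ whenever $|b^{(\mu)}|_\mu\ls\mu^{-1}$. By \eqref{fr} and Lemma \ref{dn}(c), this applies to
\[
\nu_<\cdot v_>-Hu_>=(n_>-Hu_>)-\nu_>\cdot v+(n_<-\nu_<\cdot v_<).
\]

We have reached the first equation of \eqref{red}, with
\[
Q_1=\N_1p-\sum_\mu\big(a_\mu\p u_<+u_>\p a_\mu+[\Lambda,a_\mu]Hu_>\big).
\]
This equation bounds $\|\D a\|_{H^{-1}}$, so the error $O(\e^2\|\D a\|_{H^{-1}})$ can be absorbed.

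By \eqref{id} and $H^2=-1$, the last two terms of $Q_1$ cancel when $u$ has frequency $\gg\mu$. Their sum equals $\p(a_\mu u_>)+\Lambda(a_\mu Hu_>)$, so it carries a factor of the output frequency. Together with the symbol of \eqref{K1}, this shows that $\Lambda^{1/2}Q_1$ is admissible. From \eqref{Qb} and \eqref{com} we also obtain
\begin{equation}\label{Da}
\|D_ta_\mu-\Lambda p_\mu\|_2\ls\mu^{1/4}(1+r^{1/4})\big(\|(a,p)\|_\X+\|F\|_\X\big).
\end{equation}

\textit{Step 3: The dynamic equation.}
By \eqref{nn}, $\zeta_{\sigma\sigma}\cdot\nu\simeq a_{\sigma\sigma}$. Since $\nu_<\cdot\tau=-\nu_>\cdot\tau$, the $\mu$th term of $\kappa\zeta_\sigma\cdot\tau$ has norm $O(r^{-1/4}\tilde e_\mu\|a\|_{H^{1/2}})$, which is summable. The left-hand side of \eqref{L2} is
\[
D_tp+\sum_\mu(D_tn_<-v\cdot D_t\nu_<)a_\mu-\sum_\mu(n_>-v\cdot\nu_>)D_ta_\mu .
\]
By \eqref{Dnu}, \eqref{el} and \eqref{com}, both $v\cdot D_t\nu_<$ and $D_tn_<-(\D n)_<$ are $O(\mu^{1/2}d_\mu)$. By Lemma \ref{dn}(d) and orthogonality, the first sum is then $\simeq T_{|D|\kappa}a$.

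In the second sum we make three replacements. We replace $D_ta_\mu$ by $\Lambda p_\mu$, using \eqref{Da}. We drop $v\cdot\nu_>$. We replace $n_>$ by $Hu_>$, using Lemma \ref{dn}(c). The respective costs are $(1+r^{1/4})\hat e_\mu$, $r^{1/4}e_\mu$ and $d_\mu$, and all are summable. This gives the second equation of \eqref{red}, with
\[
Q_2=\sum_\mu(Hu_>\,\Lambda p_\mu-u_>\p p_\mu)-T_{|D|\kappa}a .
\]
For $\mu\ge2$ the bracket vanishes when $u$ and $p$ have frequencies of opposite signs. Thus two high frequencies never produce a low one, and $Q_2$ is admissible. Lemma \ref{nf} and Gronwall's inequality finish the proof.
\end{proof}

\subsection{Higher derivatives}\label{highs}
\begin{prop}\label{high}
For every $m\ge3$ there is $C_m$ such that $E_m(t)\le C_mE_m(t_1)$ on $I$.
\end{prop}

\begin{proof}
By Moser's inequality and Lemma \ref{dn}(e), there is a slowly varying sequence $c_\mu$ with $\|c\|_{\ell^2}\ls E_m$ such that
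\[
\|\theta_>\|_2+\|\tau_>\|_2+\|(\K_2\bar v)_>\|_2+\mu^{-1/2}\|(u,n,v)_>\|_2\ls\alpha_\mu:=\mu^{-m-1/2}c_\mu .
\]
Put $\theta^\sharp=\theta-P_1\theta$, $V=u-in=\tau\bar v$, and
\[
\hat u=u-T_n\theta^\sharp,\qquad \hat n=n+T_u\theta^\sharp,\qquad \hat V=\hat u-i\hat n=V-iT_V\theta^\sharp .
\]
We show that $(a,p)=(\p^m\theta,\p^m\hat u)$ solves \eqref{red} with $\|(F_1,F_2)\|_\X\ls E_m$. Bounded frequencies are controlled directly by $E_m$, so we take $\mu$ large.

\textit{Step 1: The equation for $\theta$.}
Commuting $\tau$ with the multiplier in $\tau_>=i\p^{-1}(\tau\kappa)_>$ gives $\|\tau_>-i\tau\theta_>\|_2\ls\mu^{-1}k^{1/4}\alpha_\mu$. Insert this into $V=\tau_>\bar v+\tau_<\bar v$, and use $|v|\ls k^{-1/4}$ and \eqref{cauchy}. Up to $O(\mu^{-1}\alpha_\mu)$ in $L^2$,
\[
P_\mu(1+iH)V=iP_\mu(1+iH)(\theta_>V)+P_\mu\big(\tau_<[\Theta,H]\bar v_\sigma\big).
\]
In the last term $\Theta$ has frequency $\mu'\gtrsim\mu$ and $v$ has frequency $\la\ls\mu'$. Under $P_\mu$, the factor $\tau_<$ commutes with the outer $H$. Replacing it by $\tau$ costs $\mu^{-3/4}\sum_{\mu'}(\mu')^{-1/4}\alpha_{\mu'}$. By Lemma \ref{dn}(c), moving $\tau$ through $\p P_\la$ or $H\p P_\la$ then costs $\sum d_\la\alpha_{\mu'}/\mu'$. Both costs are $O(\mu^{-1}\alpha_\mu)$. With this accuracy,
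\begin{equation}\label{para}
P_\mu(1+iH)\hat V=iP_\mu(1+iH)(\theta_>V-T_V\theta^\sharp)+P_\mu[\Theta,H]V_\sigma .
\end{equation}

On the right, $\theta_{\mu'}$ meets $V_\la$ only when $\mu'\gtrsim\la\vee\mu$, and the symbol has size $\la/\mu'$. By Lemma \ref{dn}(c) we may replace $V_\la$ by $(1-iH)u_\la$ for $\la\ge2$. Now
\[
\D\theta=\hat n_\sigma-\p T_u\theta^\sharp,\qquad \hat n=H\hat u-\im(1+iH)\hat V .
\]
Applying $\p^m$ gives the first equation of \eqref{red} with an admissible right-hand side, apart from the commutator $[\D,\p^m]\theta$. We also read off from \eqref{para} that
\begin{equation}\label{sub}
\|u_\mu-\hat u_\mu\|_2+\|n_\mu-H\hat u_\mu\|_2\ls(k^{-1/4}+\mu^{-1/4})\alpha_\mu .
\end{equation}

\textit{Step 2: The equation for $\hat u$.}
Apart from the commutator of $\D$ with the paraproduct, \eqref{arc} gives
\[
\D\hat u+T_u\hat u_\sigma-\theta_{\sigma\sigma}=(n-T_n)n_\sigma-(u-T_u)\hat u_\sigma-T_{\D n}\theta^\sharp-ub,
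\qquad b=T_{n_\sigma}\theta^\sharp-(n-T_n)\kappa .
\]
An error is acceptable if its $\mu$th piece is $O(\mu^{1/2}\alpha_\mu)$ in $L^2$. By \eqref{el}, $|b|\ls1$ and $\|b_\mu\|_2\ls\mu^{3/4}\tilde e_\mu\alpha_\mu$. So $ub$ is acceptable by \eqref{sum}. By Lemma \ref{dn}(d) we may replace $\D n$ by $|D|\kappa$.

In the first two terms the derivative falls on the factor of lower or comparable frequency $\la$. In that factor we replace $n_\la,\hat u_\la$ by $Hu_\la,u_\la$, with an error $O(\la^{-1}d_\la)$. In the other factor we replace $n,u$ by $H\hat u,\hat u$. By \eqref{sub} this costs $(1+r^{1/4})e_\mu\mu^{1/2}\alpha_\mu$. After applying $\p^m$, the remaining bilinear terms are admissible.

\textit{Step 3: Commutators with $\D$.}
If $\beta$ has much lower frequency than another factor, we use $\|\beta_\sigma\|_\infty\ls1$ as in \eqref{com}. Otherwise we put $\beta$ in $L^2$. Since $\beta_\sigma=n\kappa$,
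\[
\|\beta_\mu\|_2\ls\mu^{-1/4}(r^{1/4}+r^{-1/4})\alpha_\mu .
\]
In $[\D,\p^m]\theta$, in $[\D,\p^m]\hat u$ and in the commutator with $T_n\theta^\sharp$, this is multiplied by $\mu^m$ and by factors of size $\mu^{1/4}\tilde e_\mu$, $\mu^{3/4}e_\mu$ and $\mu^{1/4}\tilde e_\mu$ respectively. All three are acceptable by \eqref{sum}. The second is the only one that needs summability in $\mu$, and it has the factor $d_\mu$.

\textit{Step 4: Conclusion.}
By \eqref{arc}, $\frac d{dt}(\|\kappa\|_2+\|u\|_2)\ls E_m$. Rellich's inequality $\|n\|_2\ls\|u\|_2$ (see \cite[Lemma A.7]{CCGGP}), together with \eqref{sub} at high frequencies, gives
\[
E_m\approx\|\kappa\|_2+\|u\|_2+\|(a,p)\|_\X .
\]
We conclude by Lemma \ref{nf} and Gronwall's inequality.
\end{proof}

\subsection{Local theory}
The scaling derivative of $\mathbf u=(\eta,\psi)$ is
\[
S\mathbf u=\big(\tfrac32t\eta_t+x\eta_x-\eta,\ \tfrac32t\psi_t+x\psi_x-\tfrac12\psi\big).
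\]

\begin{lem}\label{loc}
\begin{enumerate}
\item[(a)] Data with $\eta-s\ang x,\psi\in H^\infty$ and $\|\theta\|_\infty\ll\e_*$ generate a unique smooth solution, for a time that depends only on $E_5$.
\item[(b)] Let $\mathbf u$ satisfy \eqref{H} on $I$, and let $\mathbf u+\mathbf d$ be another smooth solution with the same $s$ and with $\|\theta\|_\infty\le\e_*$. Then
\[
\|\mathbf d(t)\|_\X\le C_0\|\mathbf d(t_1)\|_\X\exp\big(C\sup_I\|\mathbf d\|_{H^6}\big),
\]
where $C$ depends only on Sobolev norms of the two solutions.
\item[(c)] If $\mathbf u$ satisfies \eqref{H} on $I$ and $S\mathbf u(t_1)\in\X$, then $\|S\mathbf u(t)\|_\X\le C_0\|S\mathbf u(t_1)\|_\X$.
\end{enumerate}
\end{lem}

\begin{proof}
(b) For small slopes, the map $\eta_x\mapsto G(\eta)$ is analytic from $W^{1,\infty}$ to $\mathcal L(H^2,H^1)$. This is a theorem of Coifman--Meyer, see \cite[Lemma A.8]{CCGGP}. Hence $\mathbf d$ solves the linearized system with a source whose $H^1$ norm is at most $C\|\mathbf d\|_{H^3}^2\le C\|\mathbf d\|_2\|\mathbf d\|_{H^6}$. Apply Proposition \ref{lin}.

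(c) Apply (b) to $\mathbf d=\mathbf u^{[t_0]}-\mathbf u$, divide by $t_0-1$, and let $t_0\to1$. At time $t_1$ the quotients converge in $\X$ to $\frac23S\mathbf u(t_1)$, because dilations form a continuous group on $\X$. At time $t$ we take a weak limit.

(a) Replace $s\ang x$ by $s\ang x\chi(x/L)$, where $\chi$ is a smooth cutoff. The truncated data have small slope, and each $E_m$ is bounded uniformly in $L$. For data in $H^\infty$, a smooth solution exists and continues as long as its Sobolev norms stay bounded (\cite{ABZ}; see also \cite[Section 1]{IT}).

After a dilation depending only on $E_5$, the functions $\kappa,u,n$ are small in $C^1$ initially, so \eqref{H} holds with $k=1$. As long as it holds, Proposition \ref{high} bounds every $E_m$. In turn $E_5$ controls the time derivatives of $\theta,\kappa,u,n$ in $C^1$, and the $E_m$ control the Sobolev norms of $\eta_t$ and $\psi_t$. So the solutions exist, with uniform bounds, for a time independent of $L$. A subsequence converges locally to a smooth solution of slope $s$. Uniqueness follows from (b) with $k=1$.
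\end{proof}

\section{A priori bootstrap estimates}\label{s4}
It suffices to prove Theorem \ref{main} for small $\delta$. Fix such a $\delta$ and an integer $m\ge30/\delta$, and consider data as in the theorem. Let $N(t_0)$ be the least $\e$ for which the profile at time $t_0$ satisfies \eqref{H} with $k=\ang\sigma^2$.

\begin{prop}\label{boot}
Let $A$ be large, let $\e_0$ be small depending on $A$, and put $\e=A\e_0$. If $N\le\e$ on $[1,t_*]$, then $N\le\e/2$ on $[1,t_*]$.
\end{prop}

In this section implicit constants may depend on $\delta$ and $m$, but not on $A$. For $t_0\le t_*$ we work with the rescaled solution \eqref{scal}, at $t=1$ unless stated otherwise, and we drop the superscript. We write $(\dot\eta,\dot\psi)=S\mathbf u$ and $\hbar=t_0^{-2/3}$. Thus $\hbar$ is the size of the initial rounding in self-similar units.

\subsection{Growth of the energies}
On $[1/L,1]$ the rescaled solution satisfies \eqref{H} with constant $C(L)\e$. Its value at $t=1/L$ is a dilation of the profile at time $t_0/L$. By Lemma \ref{loc}(c) and Proposition \ref{high}, passing from time $t_0/L$ to time $t_0$ multiplies $\|S\mathbf u\|_\X$ by at most $C_0L^{-2/3}$, and $E_m$ by at most $C_mL^{2m/3}$. The constants $C_0$ and $C_m$ do not depend on $L$. We fix $L$ with $L^{2\delta/3}\ge C_0+C_m$ and iterate. This gives
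\begin{equation}\label{gr}
\|(\dot\eta,\dot\psi)\|_\X\ls\e_0\hbar^{1-\delta},\qquad E_m\ls\e_0\hbar^{-m-\delta}.
\end{equation}

The derivative $\frac32t_0\p_{t_0}$ of the profile is $(\dot\eta,\dot\psi)$. Integrating in $t_0$, and interpolating with $[\theta]_{3/4}\ls\e$, we get
\begin{equation}\label{low}
\big\|\eta-s|x|\big\|_2+\|\psi\|_2\ls\e_0,\qquad \|\theta\|_\infty\ls A^{-1/3}\e .
\end{equation}
By Bernstein's inequality and the choice of $m$,
\begin{equation}\label{top}
\|(\kappa_\la,u_\la,n_\la)\|_\infty\ls\e_0\la^{-10}\qquad\text{for }\la\ge\hbar^{-1-\delta}.
\end{equation}

\subsection{The stress balance}
We consider $x>0$; the other side is symmetric. Let $h=\eta-sx$, $W=\Phi_x-i\Phi_y$ and $\Delta=\sin\theta-s/\sqrt{1+s^2}$. Following \cite[Section 3]{CCGGP}, define
\begin{gather*}
\mathcal Z=\int_{-\infty}^{\eta(x)}W^2\,dy,\qquad \cP=-\tfrac12\im\mathcal Z,\qquad \cR=\cR_1+\cR_2,\\
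\cR_1=\sqrt{1+s^2}-\frac{1+s\eta_x}{\sqrt{1+\eta_x^2}},\qquad \cR_2=\tfrac12\re\big((1+is)\mathcal Z\big).
\end{gather*}
Then $\p_x\cR_1=h_x\kappa$ and $\cR_1=\frac12h_x\Delta+O(|h_x|^3)\approx h_x^2$. Holomorphy gives $\mathcal Z_x=(\eta_x-i)W^2|_{y=\eta}$. With \eqref{ww}, it follows that
\begin{equation}\label{bal}
\psi_t=(\Delta-\cP)_x,\qquad \cR_x=h_x\psi_t-\eta_t\psi_x,\qquad (\psi h_x)_t=(\psi\eta_t+\cR)_x .
\end{equation}
The definition of $S\mathbf u$ reads
\begin{equation}\label{prof}
xh_x-h=\dot\eta-\tfrac32\eta_t,\qquad x\psi_x-\tfrac12\psi=\dot\psi-\tfrac32\psi_t .
\end{equation}

Fix a large $R_0$ and a function $0\le g_0\in C_c^\infty(-1,1)$ of integral one. The \emph{wave zone} is the set of $(t_0,R)$ with $R\ge R_0$ and $R^2\le\hbar^{-1-2\delta}$. We measure the squared amplitude of the wave at $x=R$ by
\[
\Sigma(t_0,R)=R^3\int Rg_0(R(x-R))\,\cR_1\,dx .
\]

\begin{lem}\label{amp}
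In the wave zone, $\Sigma\ls(R_0^{-\delta/6}+R_0^3A^{-2/3})\e^2$.
\end{lem}

\begin{proof}
We write $R^{a+}$ for $R^{a+C\delta}$ with an absolute constant $C$. Steps 1--4 remain valid if the inequalities defining the wave zone are relaxed by a factor of two. By \eqref{gr}, $\|(\dot\eta,\dot\psi)\|_\X\ls\e R^{-2+}$.

\textit{Step 1: Bounds on the surface.}
By \eqref{el}, $|v|\ls\e\ang x^{-1/2}$. Since $\eta_t\,dx=n\,d\sigma$, condition \eqref{H} gives $|\int_x^{x'}\eta_t|\ls\e(x')^{1/3}$ for $1\le x\le x'$. We integrate \eqref{prof} from infinity, which is allowed by \eqref{low}. We integrate by parts the terms $\eta_t$ and $\Delta_x$, and use $|\cP_x|\ls|v|^2$. For $x\ge1$ this gives
\begin{equation}\label{first}
|h|\ls\e x^{-2/3}+x^{-1/2}\|\dot\eta\|_2,\qquad |\psi|\ls\e x^{-1}+x^{-1/2}\|\dot\psi\|_2 .
\end{equation}
On unit intervals with $x\approx R$, \eqref{prof} and \eqref{H} give $[\dot\eta]_{1/2}\ls\e R^{1/2}$. Interpolation with the $L^2$ bound yields $|\dot\eta|\ls\e R^{-3/4+}$. Hence, for $x\approx R$,
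\begin{equation}\label{hx}
xh_x=-\tfrac32\eta_t+O(\e R^{-2/3}),\qquad |h_x|\ls\e R^{-3/2}.
\end{equation}

Barriers give $|\Phi|\ls\e R^{-1+}$ and $|W|\ls\e R^{-1/2}$ for $|z|\gtrsim R$. At depth $d=\eta(x)-y$ below $x\ge R/8$, the interior gradient estimate gives $|W|\ls\e R^{-1+}/d$. So $|\cP|\ls\e^2R^{-3/2+}$ for $x\ge R/8$. We return to \eqref{prof} and now integrate $\cP_x$ by parts as well:
\begin{equation}\label{psi}
\psi=-\frac3{2x}(\Delta-\cP)+\psi_*,\qquad
\psi_*=x^{1/2}\int_x^\infty\Big(\frac{9(\Delta-\cP)}{4(x')^{5/2}}-\frac{\dot\psi}{(x')^{3/2}}\Big)dx' .
\end{equation}
Since $x|\Delta|\ls|h|+|\dot\eta|+|\eta_t|$, we obtain on $[R/8,8R]$
\begin{equation}\label{psi2}
|\psi|+|\psi_*|+\int_{R/8}^{8R}|\p_x\psi_*|\ls\e R^{-5/2+}.
\end{equation}

\textit{Step 2: The fluid stress is constant on average.}
A \emph{bump of scale $\ell$} is a function $g$ with $|g^{(j)}|\ls\ell^{-1-j}$, supported in a subinterval of $J=[R/2,2R]$ of length $O(\ell)$. We claim that there is a number $c$ such that, for all bumps of scale $\ell\in[R^{-1},R]$,
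\begin{equation}\label{avg}
\int g\,\cR_2=c\int g+O(\e^2R^{-4+}),\qquad\text{and}\qquad \sup_J|\cP|\ls\e^2R^{-3+}.
\end{equation}

Let $\chi$ be a cutoff equal to one on $[R/4,4R]$ and supported in $[R/8,8R]$. Split $\Phi=\Phi_1+\Phi_2$, where $\Phi_1$ is the harmonic extension of $\chi\psi$, and let $W_1,W_2$ be the complex velocities. By \eqref{psi2}, $|\Phi_1|\ls\e R^{-5/2+}$. The function $\Phi_2$ vanishes on the surface over $[R/4,4R]$, so we can use the barrier of exponent $1-\delta$ in balls of radius $R/8$. For $x\in J$ we get
\[
|W_2|\ls\e R^{-2+}\min\big((R/d)^\delta,R/d\big),\qquad
|W_1|\ls\min\big(\e R^{-1/2}+|W_2|,\ \e R^{-5/2+}/d\big).
\]
Thus $\int(|W_1|^2+|W_2|^2)\,dy\ls\e^2R^{-3+}$, which gives the bound for $\cP$.

Let $\mathcal Z_2=\int W_2^2\,dy$. Over $J$ the velocity of $\Phi_2$ is normal to the surface, so $\p_x\mathcal Z_2=(i+\eta_x)|W_2|^2$ there. The imaginary part shows that $\int_J|W_2|^2dx\ls\e^2R^{-3+}$ on the surface. Moreover $\p_x\re((1+is)\mathcal Z_2)=h_x|W_2|^2$. By \eqref{hx}, this part of $\cR_2$ is constant on $J$ up to $O(\e^2R^{-9/2+})$.

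The rest comes from the holomorphic function $G=W_1^2+2W_1W_2$. Choose $\varpi(d)$ equal to $d$ for $d\le\ell$ and to zero for $d\ge2\ell$, with bounded derivative. The function $g(x)\varpi(d)$ vanishes on the surface, so $\iint_\Omega G\,(\p_x+i\p_y)(g\varpi)=0$. On the support of $g$,
\[
(\p_x+i\p_y)(g\varpi)=(s-i)g+\ell^{-1}O\big(|h_x|+\min(1,d/\ell)\big).
\]
The bounds on $W_1$ and $W_2$ now give $|\iint gG|\ls\e^2(R^{-9/2+}+R^{-5+}/\ell)$. This proves \eqref{avg}.

\textit{Step 3: Equipartition.}
From now on $\ell=R^{14/15}$. Let $g$ be a bump of scale $\ell$. By parts, \eqref{first} and \eqref{psi2} give
\[
\Big|\int gx\psi_*h_x\Big|\ls\e^2R^{-2/3}(R/\ell)R^{-5/2+}=\e^2R^{-3-1/10+}.
\]
So \eqref{psi}, \eqref{avg} and \eqref{hx} yield
\begin{equation}\label{equi}
\begin{aligned}
\int g\,x\psi h_x&=-3\int g\,\cR_1+O(\e^2R^{-3-1/10+}),\\
\int g\,\psi\eta_t&=2\int g\,\cR_1+O(\e^2R^{-3-1/10+}).
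\end{aligned}
\end{equation}

\textit{Step 4: Changing the width of the window.}
Now let $g(x)=\ell^{-1}g_0((x-R)/\ell)$, and let $\omega$ be the compactly supported primitive of $g-Rg_0(R(\cdot-R))$. By \eqref{bal} and \eqref{prof},
\[
\tfrac32\cR_x=h_x(\tfrac12\psi+\dot\psi)-\psi_x(h+\dot\eta).
\]
We multiply by $\omega$ and integrate. The terms containing $h_x$ are $O(\e^2\ell^{1/2}R^{-7/2+})$. In the others we write $\omega\psi_x=(\omega\psi)_x-\omega'\psi$. The part with $\omega'$ is $O(\e^2R^{-5/2-2/3+})$. Also $\int(\omega\psi)_xh=-\int\omega\psi h_x$, which has been estimated already. Finally, interpolation between $L^2$ and $\dot H^1$ gives $\|\omega\psi\|_{\dot H^{1/2}}\ls\e\ell^{1/2}R^{-3/2+}$, so that $|\int(\omega\psi)_x\dot\eta|\ls\e^2\ell^{1/2}R^{-7/2+}$.

In total, $|\int\omega'\cR|\ls\e^2R^{-3-1/30+}$. With \eqref{avg} and \eqref{equi} we conclude that
\begin{equation}\label{mom}
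\Sigma(t_0,R)=-\tfrac13R^4\int g\,\psi h_x\,dx+O(\e^2R^{-1/30+}).
\end{equation}

\textit{Step 5: Transport along rays.}
For $\frac12\le t\le1$, the last identity in \eqref{bal} gives
\[
\frac d{dt}\int g(x/t)\,\psi h_x\,dx=-\frac1t\int g'(x/t)\Big(\frac xt\psi h_x+\psi\eta_t+\cR_1+\cR_2\Big)dx .
\]
The function $\ell g'$ is a bump of integral zero. We apply \eqref{avg} and \eqref{equi} to the profile at time $tt_0$. The main terms cancel because $-3+2+1=0$, so the derivative is
\[
O(\e^2\ell^{-1}R^{-3-1/10+})=O(\e^2R^{-4-1/30+}).
\]
By scaling, $R^4\int g(x/t)\psi h_x\,dx$ is the quantity in \eqref{mom} at the point $(tt_0,t^{1/3}R)$, for a window of comparable width. Hence, for small $\delta$,
\[
|\Sigma(t_0,R)-\Sigma(t_0/2,2^{-1/3}R)|\ls\e^2R^{-1/40}.
\]

We iterate until $R\le2R_0$ or $R^2\ge\frac12\hbar^{-1-2\delta}$. The errors sum to $O(\e^2R_0^{-1/40})$. In the first case \eqref{low} gives $\Sigma\ls R_0^3A^{-2/3}\e^2$. In the second case \eqref{H} and \eqref{top} give, near $x=R$,
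\[
|n|\ls\e R^{-2/3}\hbar^{-(1+\delta)/12}\ls\e R^{-1/2}\hbar^{\delta/12}.
\]
Since $\hbar\le1/R$, \eqref{hx} then gives $\Sigma\ls\e^2R^{-\delta/6}$.
\end{proof}

\subsection{Proof of Proposition \ref{boot}}
We write $o(\e)$ for a quantity bounded by $(CR_0^{-c}+C(R_0)A^{-c}+C\e)\e$ for some $c>0$. It suffices to prove \eqref{H} with constant $o(\e)$, and then to choose $R_0$, $A$ and $\e_0$ in this order. The bound for $\|\theta\|_\infty$ is in \eqref{low}.

\textit{Step 1: The profile equations.}
Let $X=z\cdot\tau$, and define $w,q$ by \eqref{wq}. Then $w=\frac32n-z\cdot\nu$ and $q=\frac32\Phi_t+z\cdot v-\frac12\phi$. Therefore
\begin{equation}\label{pa}
\tfrac32n_\sigma+X\kappa=w_\sigma,\qquad
\tfrac32\kappa+Xu=q+nw+\tfrac12\phi-\tfrac34(n^2-u^2).
\end{equation}
Also $X_\sigma=1+\frac32n\kappa-w\kappa$. By \eqref{H} and \eqref{top}, $\|\kappa\|_\infty\ls\hbar^{-1/3}$, so $\|w\kappa\|_2\ls\hbar^{1/2}$. Consequently the average of $|X_\sigma|$ over any interval of length $\gtrsim1/\la$ is $O(1+\la\hbar)$.

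Fix $\sigma_0$, and put $\rho=\ang{\sigma_0}$, $k=\rho^2$ and $X_0=X(\sigma_0)=\sigma_0+O(\e\rho)$. Let $M$ be adapted to $\la\ge2$. We apply $M$ to \eqref{pa} and freeze $X$ at $\sigma_0$, writing $(X-X_0)\kappa=((X-X_0)\theta)_\sigma-X_\sigma\theta$. By Lemma \ref{dn}(c), \eqref{gl}, \eqref{gr} and Bernstein's inequality, at $\sigma_0$ we have
\begin{equation}\label{froz}
\big|M(\tfrac32|D|u+X_0\theta_\sigma)\big|+\la^{1/2}\big|M(\tfrac32\theta_\sigma+X_0u)\big|\ls\mathcal E:=\e(1+\la\hbar^{1-\delta}).
\end{equation}
The determinant of this system is $i\xi(X_0^2-\frac94|\xi|)$. Applying $P_1$ to \eqref{pa} in the same way, and using \eqref{low}, gives $|\kappa_1|+|u_1|\ls\e/\rho$.

\textit{Step 2: Curvature and tangential velocity.}
Let $B_\la=\la^{-1/4}|\kappa_\la|+\la^{1/4}|u_\la|$, evaluated at $\sigma_0$. We show that $B_\la=o(\e)e_\la$. If $\la\vee k\le10^4R_0^2$, this follows from \eqref{low}. We assume the contrary, and note that $e_\la\ge(\la\vee k)^{-1/3}$.

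Suppose $\la\notin[k/100,100k]$. Inverting \eqref{froz} gives $B_\la\ls\mathcal E\la^{-1/4}(\la\vee k)^{-1/2}$. For $\la\le\hbar^{-1-\delta}$ we have $\mathcal E\ls\e\la^{2\delta}$. For larger $\la$ we use $\mathcal E\ls\e\la$ and take the geometric mean with \eqref{top}, with weights $12/13$ and $1/13$. In both cases $B_\la\ls\e(\la\vee k)^{-6/13}$, which suffices.

Suppose $\la\in[k/100,100k]$. By \eqref{top} we may assume $\la\le\hbar^{-1-\delta}$. Then the points near $\sigma_0$ lie in the wave zone. Decompose $P_\la$ dyadically according to the distance $b\ge\rho$ from $|\xi|$ to $\frac49X_0^2$, leaving a central band of width $\rho$. These multipliers have kernels of width at most $1/\rho$. Since $|\kappa|\ls\e\rho^{1/2}$ and $|u|\ls\e\rho^{-1/2}$, estimate \eqref{froz} holds for them too.

At distance $b$, inversion bounds $\theta$ and $\la^{-1/2}u$ by $\mathcal E/(\rho b)$. These pieces sum to $O(\e\rho^{-2+4\delta})$. The central piece of $\theta$ is a convolution of $\theta-\arctan s$ with a rapidly decaying kernel of width $1/\rho$. By Cauchy--Schwarz and Lemma \ref{amp}, it is $o(\e)\rho^{-3/2}$. The second equation in \eqref{froz} gives the same bound for the central piece of $\la^{-1/2}u$. Thus $B_\la=o(\e)$.

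\textit{Step 3: Normal velocity.}
For $\la\ge\max(k,2)$, the bound for $n_\la$ follows from Step 2 and Lemma \ref{dn}(c). For the other frequencies we claim that
\[
|\phi(\sigma)-\phi(\sigma_0)|\le o(\e)\,k^{-1/3}|\sigma-\sigma_0|^{11/12}\qquad\text{for all }\sigma .
\]
Suppose $|\sigma-\sigma_0|\le\rho/2$. For $\phi-P_1\phi$ the claim follows from Step 2, and for $P_1\phi$ from the two bounds $|u_1|\ls\e/\rho$ and $|P_1\phi|\ls\e_0$. For larger distances it follows from $\|\phi\|_\infty=o(\e)$.

The barrier of exponent $11/12$ extends this bound to $\Phi$. Hence $|\nabla\Phi|\le o(\e)k^{-1/3}d^{-1/12}$ at depth $d$. The conjugate of $\Phi$ therefore obeys the same H\"older bound near $\sigma_0$. Its tangential derivative is $-n$, so $|n_\la|\le o(\e)k^{-1/3}\la^{1/12}$. This is the required estimate for $\la\le\max(k,2)$.\qed

\section{Proof of the main theorem and its corollary}\label{s5}

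\begin{proof}[Proof of Theorem \ref{main}]
\textit{Step 1: Global existence.}
Let $[1,t_*)$ be the maximal interval of existence with small slope. By Lemma \ref{loc}(c) with $k=1$, applied on short rescaled intervals, $x\p_x(\eta-s\ang x)$ and $x\psi_x$ are bounded in $L^2$ locally in time. In particular
\[
|\psi(x')-\psi(x)|\le C\min\big(1,\ang{x'-x}/\ang x\big).
\]
A barrier shows that the oscillation of $\Phi$ on unit balls centred on the surface is $O(\ang x^{-11/12})$. Interpolating with the $H^{m+2}$ bounds, we find that $\kappa,u,n$ and their first derivatives are $O(\ang x^{-3/4})$. Since $3/4>2/3$, the function $N$ is finite and continuous. The same argument at $t=1$ gives $N(1)\ls\e_0$.

By Proposition \ref{boot}, $N\le A\e_0$ on $[1,t_*)$. Then \eqref{gr} and Lemma \ref{loc}(a) give $t_*=\infty$. The bounds in (i) are \eqref{H} and \eqref{el} in the original variables.

\textit{Step 2: Convergence.}
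Let $(f^t,\varphi^t)$ be the profile at time $t$. Integrating \eqref{gr} in $\log t$, we obtain a limit $(f,\varphi)$ with
\[
\|(f^t-f,\varphi^t-\varphi)\|_\X\ls\e_0\hbar^{1-\delta},\qquad\hbar=t^{-2/3}.
\]
With \eqref{gl} this gives $\|P_\la(f^t-f)\|_\infty\ls\e_0\min(\hbar^{1-\delta},\la^{-7/4})$. Summing over $\la$ and undoing the scaling proves the estimates in (ii).

By \eqref{H}, the profiles converge in $C^2_{\rm loc}\times C^1_{\rm loc}$, and the surface velocities converge locally uniformly. The traces converge uniformly, so the harmonic extensions converge too. Since $(\dot\eta,\dot\psi)\to0$, we can pass to the limit in \eqref{prof}. Thus $(f,\varphi)$ is a self-similar profile.

It is smooth by the bootstrap of \cite[Section 7.1, Step 4]{CCGGP}. If $f\in C^{j,\alpha}_{\rm loc}$, the kinematic equation gives Neumann data in $C^{j-1,\alpha}_{\rm loc}$, so the potential is $C^{j,\alpha}_{\rm loc}$ up to the boundary. The dynamic equation then gives $f\in C^{j+1,\alpha}_{\rm loc}$.

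\textit{Step 3: The limit depends only on $s$.}
Let $\mathbf u^b$, $0\le b\le1$, be the solution with data $(s\ang x+bh_0,b\psi_0)$. On bounded time intervals all Sobolev norms are bounded uniformly in $b$. By Lemma \ref{loc}(b) and interpolation, $\mathbf u^b$ is continuous in $b$ in every Sobolev norm.

Fix $t$. If $|b-b'|$ is small enough, the exponential factors in Lemma \ref{loc}(b) are as close to one as we wish. The iteration that proved \eqref{gr} then shows that the profiles of $\mathbf u^b$ and $\mathbf u^{b'}$ at time $t$ differ by $O(|b-b'|\e_0\hbar^{1-\delta})$ in $\X$. The implicit constant does not depend on $t$. We sum over a partition of $[0,1]$ and let $t\to\infty$. It follows that $(f,\varphi)$ equals the limit $(f_s,\varphi_s)$ for the data $(s\ang x,0)$, which is even by uniqueness.

\textit{Step 4: The profile.}
For the data $(s\ang x,0)$ we have $\e_0=|s|$. The bounds in (iii) follow by letting $t\to\infty$ in \eqref{el}, \eqref{first} and \eqref{hx}.
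\end{proof}

\begin{proof}[Proof of Corollary \ref{select}]
For $t\ge0$ we have $\eta^\ell(x,t)=\ell\,\eta(x/\ell,1+t\ell^{-3/2})$, where $\eta$ is given by Theorem \ref{main}, and similarly for $\psi^\ell$. By (ii),
\[
\|\eta^\ell(t)-\eta_s(t+\ell^{3/2})\|_\infty+\|\psi^\ell(t)-\psi_s(t+\ell^{3/2})\|_2\ls\ell(1+t\ell^{-3/2})^{1/2}\to0 .
\]
For fixed $t>0$ both slopes are bounded in $C^{3/4}$ by \eqref{gl}, so their difference tends to zero uniformly. By (iii), $(\eta_s-s|x|,\psi_s)$ is continuous in $t\ge0$ with values in $L^\infty\times L^2$ and vanishes at $t=0$. Also $\p_x\eta_s$ is continuous in $t>0$ with values in $L^\infty$. This proves the claim for $t\ge0$. For $t\le0$, apply the same argument to $(\eta_0,-\psi_0)$ and reverse time.
\end{proof}

\appendix
\section{Estimates for the Cauchy integral}\label{app}
We prove Lemma \ref{dn}. Put $l=\sigma-\sigma'$. Since $\Gamma/l^2=\p_\sigma\p_{\sigma'}\log\av\tau$ and $\Gamma_1/l^2=\p_\sigma\p_{\sigma'}\av\theta$, the operators $\K_1$ and $\K_2$ have symmetric kernels and annihilate constants. We write $\dot P_\la$, $\la\in2^{\mathbb Z}$, for the homogeneous projections.

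\subsection*{Proof of (a)}
The bound for $\K_1$ follows from its symbol and \eqref{gl}. If $\la\vee\mu\ls1$, only the smooth part of $\theta$ contributes, and its kernel is $O(\e\ang l^{-2})$.

The function $\Gamma_2$ vanishes to second order in the differences of $\theta$. Hence $|\Gamma_2|\ls\e^2\min(|l|^{3/2},1)$. Moreover, moving $\sigma$ by $|a|\le|l|/2$ changes $\Gamma_2/l^2$ by $O(\e^2|a|^{3/4}l^{-2}\min(|l|^{3/4},1))$. Let $g$ have frequencies $\ls\mu$ and $\|g\|_p=1$. Subtracting the constant $g(\sigma)$ from $g$, we get
\[
\|\K_2g(\cdot+a)-\K_2g\|_p\ls\e^2|a|^{1/2}\min(1,\mu|a|)
+\e^2|a|^{3/4}\int\frac{\min(|l|^{3/4},1)\min(1,\mu|l|)}{l^2}\,dl .
\]
Therefore
\begin{equation}\label{K2}
\|\dot P_\la\K_2g\|_p\ls\e^2\la^{-3/4}\min(\mu^{1/4},\mu^{3/4})\qquad\text{for }\la\ge\max(\mu,1).
\end{equation}
The case $\la<\mu$ follows by symmetry. The case $\la=\mu=1$ follows because the kernel is integrable. Note that this argument also applies to complex $\theta$ with $\|\theta\|_{C^{3/4}}\ls\e$.

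\subsection*{Proof of (c)}
By (a) and \eqref{gl}, $|P_\la\K_2\bar v|\ls\e^2\la^{-2/3}$. In $\K_1$ we use the pointwise bound \eqref{H} for $\theta$:
\[
|P_\la\K_1\bar v|\ls\e^2\la^{-3/4}+\e^2\sum_\mu(\la\wedge\mu)(\la\vee\mu)^{-3/4}e_{\la\vee\mu}\,\mu^{-1/4}\ls\e^2d_\la .
\]
For the commutator we may assume that $\la$ is large. Split $\tau=\tau_<+\tau_>$ at $\mu=\la$. Only frequencies of $v$ comparable to $\la$ enter $[M,\tau_<]\bar v$, so this term is $O(\e^2\la^{-1}\tilde e_\la e_\la)$. The term with $\tau_>$ is $O(\e^2\la^{-1}r^{1/4}e_\la)$. Finally take $M=(1+iH)P_\la$. Then $Hu_\la-n_\la=\im M(\tau\bar v)$, and $M\bar v=-i\p^{-1}P_\la\K\bar v$ by \eqref{cauchy}.

\subsection*{Proof of (b)}
Let $q$ be real, and let $F=q-iq^*$ be the trace of a holomorphic function, so that $q^*_\sigma=\N q$. The Cauchy integral on a Lipschitz graph is bounded on $L^2$, so we may normalize $\|q^*\|_2\ls\|q\|_2$; see \cite[Appendix A.2]{CCGGP}. By \eqref{cauchy},
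\begin{equation}\label{Nq}
\N q-|D|q=\re\K F=\K_1q^*+\re\K_2F .
\end{equation}
By (a) and Schur's test, $\K_1$ maps $L^2$ to $H^{-1/4}$ and $H^{3/4}$ to $H^{1/2}$, while $\K_2$ and $\K_1H-\N_1$ map $L^2$ to $H^{1/2}$. So \eqref{Nq} gives $\|q^*-Hq\|_{H^{3/4}}\ls\|q\|_2$. Using \eqref{Nq} once more proves the first claim.

For the second, $\N\bar v=i\bar v_\sigma=|D|\bar v+i\K_1\bar v+\K_2\bar v$. By \eqref{cauchy} and (c), $|H\bar v_\mu-i\bar v_\mu|\ls\mu^{-1}$ for $\mu\ge2$. Then (a) gives $|P_\la(\N-\N_0)\bar v|\ls\la^{-3/4}\log(2\la)$.

\subsection*{Proof of (d)}
For all $\la,\mu\in2^{\mathbb Z}$ we have, on $L^\infty$,
\begin{equation}\label{hom}
\|\dot P_\la\K\dot P_\mu\|\ls\e(\la\wedge\mu)^{3/4}(\la\vee\mu)^{1/4}\ang{\la\vee\mu}^{-3/4}.
\end{equation}
For $\la\vee\mu\ge1$ this follows from \eqref{K1} and \eqref{K2}. Otherwise it follows from $|\Gamma|\ls\e$ and the identity
\[
\int g_1\K g_2=\frac1{2\pi}\iint\frac{\Gamma}{l^2}\,(g_1(\sigma)-g_1(\sigma'))(g_2(\sigma)-g_2(\sigma'))\,d\sigma\,d\sigma' .
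\]

Take $q=\kappa-\frac12|v|^2$ in \eqref{Nq}. Let $\gamma_\la=\max(\la^{1/4},\la^{-1/2})$ and $B=\sup_\la\|\dot P_\la F\|_\infty/\gamma_\la$, which is finite. By \eqref{hom},
\[
\|\dot P_\la\K F\|_\infty\ls\e B\la\gamma_\la\ang\la^{-3/4}\ls\e B\la^{1/2}.
\]
Since $\|\dot P_\la q\|_\infty\ls\e\gamma_\la$, \eqref{Nq} gives $B\ls\e+\e B$. Hence $B\ls\e$. By \eqref{arc},
\[
\D n-|D|\kappa=\re\K F-\tfrac12|D||v|^2-(un)_\sigma+n^2\kappa,
\]
and \eqref{gl} bounds the last three terms.

\subsection*{Proof of (e)}
We use Meyer's telescoping argument. Displaying the dependence on $\theta$, we write
\[
\K_2\bar v=\K_2[\theta_1]\bar v_1+\sum_{\la\ge2}\Big(\K_2[\theta_{\le\la}]\bar v_\la+\big(\K_2[\theta_{\le\la}]-\K_2[\theta_{\le\la/2}]\big)\bar v_{\le\la/2}\Big).
\]
By (a), $\|\K_2[\theta_{\le\la}]\bar v_\la\|_2\ls\la^{-1/2}\|v_\la\|_2$ for every $\la\ge1$.

In the last term, the change in $\Gamma_2$ is bounded by the oscillation of $\theta_{\le\la}$ and $\theta_{\le\la/2}$ between $\sigma$ and $\sigma'$, times $|\theta_\la(\sigma)|+|\theta_\la(\sigma')|+\av|\theta_\la|$. We subtract from $\bar v_{\le\la/2}$ its value at $\sigma$. The truncations of $\theta$ and $v$ obey \eqref{el}, so this term has $L^2$ norm at most
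\[
C\|\theta_\la\|_2\Big(\int_{|l|\le1}\min\big(k|l|,(k|l|)^{-1}\big)^{1/2}\frac{dl}{|l|}+\int_{|l|\ge1}\frac{dl}{l^2}\Big)\ls\|\theta_\la\|_2 .
\]
Here the weight is frozen only in the range $|l|\le1$.

The same bounds hold after translating the truncated functions by $ib$ with $|b|\le1/\la$. The operator $\K_2$ is analytic in $\theta$ and commutes with translations. So the $\la$th summand extends holomorphically to a strip of width $1/\la$, with the same bound, and its part at frequency $\mu$ gains a factor $e^{-c\mu/\la}$. Summing over $\la$ gives
\[
\|\K_2\bar v\|_{H^{m+1/2}}\ls\|\kappa\|_{H^{m-1/2}}+\|v\|_{H^m}\ls E_m .
\]
This completes the proof of Lemma \ref{dn}.\qed

\end{document}
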